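\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\begin{abstract}
We prove that the first singularity of a closed surface moving by mean
curvature in $\R^3$ can be a bubble tower of any height. For each $N$ we
construct a flow of immersed tori which concentrates, at one point and in
finite time, $N$ non-flat minimal surfaces of Enneper type at scales
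$\lambda_1(t)\ll\dots\ll\lambda_N(t)\ll\sqrt{|t|}$. Each bubble sits at the
branch point of the next larger one. The scales are explicit powers of $|t|$,
governed by $N$ integers that can be prescribed, and the bubbles account for
all of the curvature that concentrates.
\end{abstract}

\title[Bubble towers for mean curvature flow]{Finite time bubble towers of
any height for mean curvature flow in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

We construct singularities with many length scales for the mean curvature
flow of closed surfaces in $\R^3$. Up to reparametrisation, this is the equation
\begin{equation}\label{eq:mcf}
(\partial_tX)^{\perp}=\vec H
\end{equation}
for a family of immersions $X(\cdot,t)$. We put the singular time at $t=0$.
Rescaling a flow at a length much smaller than $\sqrt{|t|}$ may produce a
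non-flat minimal surface, which we call a bubble. The question we address is
whether bubbles can be \emph{nested}, a smaller one forming at a singular
point of a larger one, and whether there is any bound on the depth of the
nesting. We show that \emph{every depth occurs}, already for surfaces in $\R^3$.

We first describe the bubbles. Identify $\R^3=\C\times\R$. For polynomials
$P,Q$, the Weierstrass formula
\begin{equation}\label{eq:weier}
W[P,Q](z)=\Big(\int_0^zP^2-\overline{\int_0^zQ^2},\ \ 2\re\int_0^zPQ\Big)
\end{equation}
defines a conformal minimal immersion, branched at the common zeros of $P$
and $Q$. Its metric $\Lambda|dz|^2$, unit normal $\nu$ and second fundamental
form $A$ satisfy
\begin{equation}\label{eq:weiermetric}
\Lambda=(|P|^2+|Q|^2)^2,\qquad
\Lambda|A|^2=|\nabla\nu|^2=\frac{8|PQ'-QP'|^2}{(|P|^2+|Q|^2)^2}.
\end{equation}
Let $d_j=1$ for odd $j$ and $d_j=3$ for even $j$, and set
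\[
e_0=0,\qquad e_j=d_1+\dots+d_j,\qquad m_j=2e_j+1 .
\]
The $j$-th bubble is
\[
E_j=W[\zeta^{e_{j-1}},\zeta^{e_j}]\quad(j\text{ odd}),\qquad
E_j=W[\zeta^{e_j},\zeta^{e_{j-1}}]\quad(j\text{ even}).
\]
Thus $E_1$ is Enneper's surface, and for $j\ge2$ the surface $E_j$ has one
branch point, at $\zeta=0$. The tangent cone of $E_j$ is the horizontal plane
with multiplicity $m_{j-1}$ at $\zeta=0$, and with multiplicity $m_j$ at
infinity. Its total curvature is $\int|A|^2d\mu=8\pi d_j$.

Let $\T=\C/(\Z+i\Z)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $N\ge1$ and let $a_1>\dots>a_N>a_{N+1}=0$ be integers. Set
\[
r_j(t)=|t|^{a_j},\qquad \lambda_j(t)=|t|^{\gamma_j},\qquad
\gamma_j=\sum_{i=j}^Nm_i(a_i-a_{i+1}).
\]
There are $\tau_0>0$ and a smooth family of immersions
$X:\T\times(-\tau_0,0)\to\R^3$ solving \eqref{eq:mcf}, with the following
behaviour as $t\to0$.
\begin{enumerate}
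\item[(i)] For each $j=1,\dots,N$,
\[
\lambda_j(t)^{-1}X\big(r_j(t)\zeta,t\big)\longrightarrow E_j(\zeta)
\quad\text{in }C^2_{\rm loc}(\C).
\]
\item[(ii)] $X(\cdot,t)$ converges, uniformly on $\T$ and smoothly away from
$0$, to a map $X(\cdot,0)$ which is an immersion of $\T\setminus\{0\}$ and
has a branch point of multiplicity $m_N$ at $0$.
\item[(iii)] No other curvature concentrates: as measures on $\T$,
\[
|A|^2d\mu_t\rightharpoonup|A|^2d\mu_0+8\pi(d_1+\dots+d_N)\,\delta_0 .
\]
\item[(iv)] $\max_\T|A(\cdot,t)|\sim\lambda_1(t)^{-1}$, while
$\max_\T|\vec H(\cdot,t)|$ stays bounded.
\end{enumerate}
\end{thm}

\begin{rem}
Since $\gamma_1>\dots>\gamma_N\ge3$, all $N$ scales are of type II and any two
are separated by a power of $|t|$. For example, $N=2$ and $(a_1,a_2)=(2,1)$
give $\lambda_1=|t|^{12}$ and $\lambda_2=|t|^9$. Products with $\R^k$ give
complete hypersurface flows with such towers in every higher dimension.
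\end{rem}

\begin{rem}
Our surfaces have self-intersections. This cannot be avoided: by \cite{LW},
a closed embedded flow in $\R^3$ cannot satisfy (iv). We do not know whether
towers occur for embedded hypersurfaces of higher dimension.
\end{rem}

\subsection{Previous results}
By Huisken's monotonicity formula \cite{Hu}, singularities of \eqref{eq:mcf}
look self-similar at the scale $\sqrt{|t|}$. For surfaces, Ilmanen \cite{Il}
showed that the limits at this scale are branched self-shrinkers, possibly
with multiplicity. For embedded surfaces in $\R^3$, Bamler and Kleiner
\cite{BK} proved that the multiplicity is one, and Li and Wang \cite{LW}
proved that the mean curvature is unbounded at the first singular time.

Several type II singularities are known. Those of immersed curves \cite{An}
and of degenerate neckpinches \cite{AV} are modelled on translating solitons.
The closest predecessor of Theorem~\ref{thm:main} is due to Vel\'azquez
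\cite{Ve}: in $\R^{2n}$, $n\geq4$, a smooth minimal hypersurface shrinks onto
the vertex of the Simons cone. These flows were analysed further by Guo and
Sesum \cite{GS}, and Stolarski \cite{St} showed that some of them have bounded
mean curvature. Minimal necks also model singularities of Lagrangian mean
curvature flow; see \cite{Ne,LSS}. In these models a smooth bubble is attached
directly to the self-similar region. We know of no earlier finite time
singularity of \eqref{eq:mcf}, in any dimension or codimension, in which one
bubble forms at a singular point of another.

Towers are known for other parabolic equations over infinite time intervals.
Examples were given by Topping \cite{To} for the harmonic map flow, by
Daskalopoulos, del Pino and Sesum \cite{DDS} for the Yamabe flow, and by del
Pino, Musso and Wei \cite{DMW} for the energy critical heat equation. In
finite time, van der Hout \cite{vdH} ruled them out for the corotational
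harmonic map flow.

Several of our tools are classical. Treating $z$ and $\bar z$ as independent
variables is the method of Vekua \cite{Vk}. Imposing symmetry to remove Jacobi
fields is standard in gluing constructions for minimal surfaces, as in
\cite{Ka}. Separating inner from outer problems is the basis of parabolic
gluing, as in \cite{DMW}, and right inverses are patched with logarithmic
cutoffs in \cite[Chapter 7]{DK}.

\subsection{Notation}
We write $\tau=-t$ and $m=m_N\ge3$. On $\T$, $|z|$ is the flat distance to $0$.
The symbols $\nabla,\Delta$ are Euclidean unless they carry a subscript $g$.
The dot product is extended bilinearly to $\C^3$. We write $a\lesssim b$ if
$a\le Cb$, and $a\sim b$ if also $b\lesssim a$. Constants may depend on $N$,
the $a_j$ and the choices made in Section~\ref{sec:approx}. They never depend
on $\tau_0$, and dependence on the parameter $\delta$ of
Section~\ref{sec:inverse} is indicated.

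Let $S(w,h)=(iw,-h)$, an isometry of $\C\times\R$ with determinant $-1$.
A map $X$ is \emph{equivariant} if $X(iz)=SX(z)$. A real function $u$ is
\emph{admissible} if $u(iz)=-u(z)$. The normal of an equivariant immersion
satisfies $\nu(iz)=-S\nu(z)$, so $X+u\nu$ is equivariant exactly when $u$ is
admissible. Admissible functions contain only angular frequencies
$k\equiv2\pmod 4$.

We use the standard local and Schauder estimates for uniformly parabolic
equations, for which see \cite{Li}.

\section{Starting point: exact flows near a branch point}

A polynomial family of minimal discs can be corrected to an exact local
solution of \eqref{eq:mcf}, no matter how it degenerates. The correction is
multiplicative, and is therefore small at all scales at once.

\begin{prop}\label{prop:local}
Let $P,Q$ be polynomials in $(z,t)$ and let
$M(\cdot,t)=W[P(\cdot,t),Q(\cdot,t)]$. Near $(0,0)\in\C\times\R$ there are a
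real analytic map $Y$ into $\R^3$ and a real analytic map $G$ into
$GL_3(\C)$ such that
\begin{equation}\label{eq:factor}
Y(0,t)=0,\qquad G(0,t)=I,\qquad Y_z=G\,M_z .
\end{equation}
Wherever $M_z\neq0$, the map $Y$ is a conformal immersion solving
\eqref{eq:mcf}. If $M$ is equivariant, so is $Y$.
\end{prop}

\begin{proof}
For a conformal immersion, $\vec H=2Y_{z\bar z}/(Y_z\cdot Y_{\bar z})$, and
the tangential part of a vector $V$ is
$[(V\cdot Y_{\bar z})Y_z+(V\cdot Y_z)Y_{\bar z}]/(Y_z\cdot Y_{\bar z})$.
With $w=\bar z$, equation \eqref{eq:mcf} thus takes the polynomial form
\begin{equation}\label{eq:poly}
2Y_{zw}=(Y_z\cdot Y_w)Y_t-(Y_t\cdot Y_w)Y_z-(Y_t\cdot Y_z)Y_w .
\end{equation}
Write $M=f(z,t)+f^*(\bar z,t)$, where $f$ is a $\C^3$-valued polynomial with
$f(0,t)=0$ and $f^*$ has the conjugate coefficients. We regard $z,w,t$ as
independent complex variables and impose
\begin{equation}\label{eq:goursat}
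Y(z,0,t)=f(z,t),\qquad Y(0,w,t)=f^*(w,t).
\end{equation}

\emph{(1): Existence.} The terms of degree $k-2$ in $(z,w)$ on the right of
\eqref{eq:poly} involve only terms of $Y$ of degree at most $k-1$. Hence
\eqref{eq:poly}, \eqref{eq:goursat} have a unique formal power series
solution. Let $\varphi(x,t)$ be a polynomial with nonnegative coefficients
and $\varphi(0,t)=0$ which majorises each component of $f$. By the
Cauchy--Kovalevskaya theorem, the problem
\[
\Phi_{xx}=\varphi_{xx}+5\,\Phi_x^2\,\Phi_t,\qquad \Phi(0,t)=0,\qquad
\Phi_x(0,t)=\varphi_x(0,t)
\]
has an analytic solution near the origin. The recursion for its coefficients
shows that $\Phi$ majorises $\varphi$.

We claim that $\Phi(z+w,t)$ majorises each component of $Y$. For monomials
not divisible by $zw$ this follows from \eqref{eq:goursat}. For the others we
use induction on the degree in $(z,w)$. Each component of the right side of
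\eqref{eq:poly} is a sum of nine products. So, in the degree under
consideration, $Y_{zw}$ is majorised by $5(\Phi_x^2\Phi_t)(z+w,t)$, and hence
by $\partial_z\partial_w[\Phi(z+w,t)]$. This proves the claim, and the series
for $Y$ converges.

The map $\overline{Y(\bar w,\bar z,\bar t)}$ solves the same problem. By
uniqueness, $Y$ is real when $w=\bar z$ and $t\in\R$. If $M$ is equivariant,
the same argument applies to $S^{-1}Y(iz,-iw,t)$.

\emph{(2): Factorisation and conformality.} Equation \eqref{eq:poly} reads
$\partial_wY_z=BY_z$, where $B$ is the analytic matrix
\[
By=\tfrac12\big[(y\cdot Y_w)Y_t-(Y_t\cdot Y_w)y-(Y_t\cdot y)Y_w\big].
\]
Let $\partial_wG=BG$ with $G|_{w=0}=I$. Then $G$ is invertible and
$Y_z=Gf_z=GM_z$. Since $y\cdot By=-\frac12(Y_t\cdot Y_w)\,y\cdot y$, the
function $Y_z\cdot Y_z$ solves a homogeneous linear ODE in $w$. It vanishes
at $w=0$, because $M$ is conformal, and so it vanishes identically. Now
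restrict to $w=\bar z$.
\end{proof}

\section{Outline of the construction}

We apply Proposition~\ref{prop:local} to polynomials built from $N+1$
monomials, placed alternately in $P$ and in $Q$. As $|z|$ increases, each
monomial in turn becomes dominant, and each change of dominance produces one
bubble. This gives a tower on a disc. In Section~\ref{sec:approx} we close the
disc up to a torus $\Psi$, which solves \eqref{eq:mcf} up to an error
supported away from $z=0$.

It remains to remove this error by a normal perturbation $u$ without
disturbing the tower. For this, $u$ must vanish to high order at the singular
point. We are free to choose the initial data, and the main task is to find
a right inverse of the linearised operator which preserves high order
vanishing. We assemble it from three kinds of pieces.
\begin{itemize}
\item On each bubble we solve on the whole time axis
(Section~\ref{sec:bubble}). Some bubbles are unstable, but none has a bounded
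admissible Jacobi field, and this suffices.
\item In the self-similar region the surface is close to an $m$-fold plane.
There we solve forwards in time and subtract Taylor polynomials
(Section~\ref{sec:cone}).
\item Away from the singular point we solve an ordinary initial value problem.
\end{itemize}
The pieces are joined in Section~\ref{sec:inverse}, and
Section~\ref{sec:exact} concludes by a contraction argument.

\section{Construction of the approximate solution}\label{sec:approx}

\subsection{The tower on a disc}
For $0\le j\le N$ let $c_j=\prod_{j<i\le N}r_i^{d_i}$, and set
\[
P=\sum_{j\text{ even}}c_jz^{e_j},\qquad Q=\sum_{j\text{ odd}}c_jz^{e_j}.
\]
These are polynomials in $(z,t)$, since $r_j=(-t)^{a_j}$. We have
$P(iz)=P(z)$ and $Q(iz)=iQ(z)$, so $M=W[P,Q]$ is equivariant. Let $Y$ be given
by Proposition~\ref{prop:local}. From the definitions,
\begin{equation}\label{eq:balance}
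c_{j-1}r_j^{e_{j-1}}=c_jr_j^{e_j}=(\lambda_j/r_j)^{1/2},\qquad 1\le j\le N .
\end{equation}
We use three weights and one auxiliary function $p$:
\[
\ell=|z|+r_1,\qquad p=\prod_{j=1}^N(|z|+r_j)^{d_j},\qquad \sigma=\ell p^2,
\qquad \rho=(|z|^{2m}+\tau)^{\frac1{2m}} .
\]
Here $\ell$ is the local scale in the variable $z$, $\sigma$ is the local scale
in $\R^3$, and $\rho$ measures the distance to the singular point of spacetime.
The corresponding quantities on $E_j$ are
\[
\Lambda_j=(|\zeta|^{2e_{j-1}}+|\zeta|^{2e_j})^2,\qquad
V_j=\frac{8d_j^2|\zeta|^{2d_j}}{(1+|\zeta|^{2d_j})^2},\qquad
\sigma_j=\ell_j\Lambda_j^{1/2},
\]
with $\ell_1=1+|\zeta|$ and $\ell_j=|\zeta|$ for $j\ge2$. By
\eqref{eq:weiermetric}, $E_j$ has metric $\Lambda_j|d\zeta|^2$ and satisfies
$\Lambda_j|A|^2=|\zeta|^{-2}V_j$. Recalling that $r_{N+1}=1$, we cover the
plane by the zones
\[
Z_j=\{r_j\tau^{0.9}\le|z|\le r_{j+1}\tau^{0.2}\}\quad(1\le j\le N),\qquad
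Z_{N+1}=\{|z|\ge\tau^{0.9}\},
\]
where the lower bound is omitted for $j=1$.

\begin{lem}\label{lem:zones}
For small $|z|$ and small $\tau>0$,
\begin{equation}\label{eq:size}
|Y_z|\sim p^2,\qquad |\nabla^kY_z|\lesssim_k\ell^{-k}p^2,\qquad
|\nabla\nu_Y-\nabla\nu_M|\lesssim1 .
\end{equation}
Let $\Lambda$ and $A$ refer to $Y$. In $Z_j$ with $j\le N$, and with
$\zeta=z/r_j$,
\begin{equation}\label{eq:zonej}
\begin{gathered}
\Lambda=(\lambda_j/r_j)^2\Lambda_j\big(1+O(\tau^{0.1})\big),\qquad
\ell^2\big|\Lambda|A|^2-|z|^{-2}V_j\big|\lesssim\tau^{0.1},\\
\ell\sim r_j\ell_j,\qquad \sigma\sim\lambda_j\sigma_j,\qquad
\sigma^2\lesssim\tau^{1.2},\qquad \rho^{2m}\sim\tau .
\end{gathered}
\end{equation}
In $Z_{N+1}$ we have $\ell\sim|z|$, $\sigma\sim|z|^m$ and
\begin{equation}\label{eq:zonecone}
\big||z|^{2-2m}\Lambda-1\big|+\ell^2\Lambda|A|^2\lesssim\tau^{0.1}+|z| .
\end{equation}
\end{lem}

\begin{proof}
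The ratio of $c_i|z|^{e_i}$ to $c_{i-1}|z|^{e_{i-1}}$ is $(|z|/r_i)^{d_i}$.
Hence the largest monomial has size $\prod_i\max(|z|,r_i)^{d_i}\sim p$.
Moreover $r_i\le\tau r_{i+1}$. So in $Z_j$ every monomial with index other
than $j-1$ and $j$ is $O(\tau^{0.1}p)$, and its derivative is
$O(\tau^{0.1}p/\ell)$. One of the two remaining monomials belongs to $P$ and
the other to $Q$, so they cannot cancel. In $Z_{N+1}$ only $z^{e_N}$ remains.
It follows that
\begin{equation}\label{eq:PQ}
|P|+|Q|\sim p\quad\text{on }\C .
\end{equation}
Cauchy's estimates on discs of radius $\ell$ give
$|\partial_z^kM_z|\lesssim_k\ell^{-k}p^2$. With \eqref{eq:factor} we obtain
the first two bounds in \eqref{eq:size}.

The normals are $\nu_Y=\mathbf n(Y_z)$ and $\nu_M=\mathbf n(M_z)$, where
$\mathbf n(y)$ is the unit vector along $\im y\times\re y$. This function is
homogeneous of degree zero and smooth near the nonzero null vectors. The third
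bound follows from the chain rule, using $|G-I|\lesssim|z|\le\ell$,
$|\nabla G|\lesssim1$ and $|\nabla M_z|\lesssim|M_z|/\ell$.

Inserting the dominant monomials in \eqref{eq:weiermetric}, and using
\eqref{eq:balance}, gives the stated bounds on $\Lambda$ and
$\Lambda|A|^2=|\nabla\nu|^2$ with $M$ in place of $Y$. Passing from $M$ to $Y$
changes $\Lambda$ by a factor $1+O(|z|)$ and changes $\ell^2|\nabla\nu|^2$ by
$O(\ell)$. The comparisons of weights follow from the definitions. For
instance, in $Z_j$ with $j\le N$ we have
$\sigma\le(|z|+r_N)^m\lesssim\tau^{0.6}$.
\end{proof}

\subsection{Closing the disc}
At $t=0$ we have $M=(z^m/m,0)$ if $N$ is even, and $M=(-\bar z^m/m,0)$ if $N$
is odd. In particular $Y(\cdot,0)$ is an immersion on a punctured disc.

\begin{lem}\label{lem:close}
There is a smooth equivariant map $\Psi_0:\T\to\R^3$ which equals
$Y(\cdot,0)$ near $0$ and is an immersion of $\T\setminus\{0\}$.
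\end{lem}

\begin{proof}
We use Gromov's theorem on convex integration \cite[\S2.4]{Gr},
\cite[Chapter 18]{EM}. It states that if an open, ample, first order relation
for sections of a fibre bundle has a formal solution which is a true solution
near a closed set, then it has a true solution which agrees with the given one
near that set.

The points with nontrivial stabiliser under $z\mapsto iz$ are $0$,
$o=\frac{1+i}2$, and the pair $\{\frac12,\frac i2\}$. Near $o$ put
$\Psi_0(o+\xi)=(\xi,0)$. Near $\frac12$ we shall use one of the two germs
\begin{equation}\label{eq:germs}
\Psi_0(\tfrac12+\xi)=(\xi,0),\qquad \Psi_0(\tfrac12+\xi)=(\bar\xi,0),
\end{equation}
and equivariance then defines $\Psi_0$ near $\frac i2$.

Remove small discs around these four points. The group $\Z_4$ acts freely on
the rest, and the quotient $\Sigma$ is a sphere with three holes. Equivariant
maps are sections of a flat $\R^3$-bundle $\mathcal V\to\Sigma$. Immersions
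are the sections with injective covariant derivative. This relation is open.
It is ample because the complement of a line in $\R^3$ is connected and has
convex hull $\R^3$. So it suffices to extend the prescribed boundary
derivatives to an injective bundle map $T\Sigma\to\mathcal V$.

Such maps are sections of a bundle whose fibre retracts onto $SO(3)$. The
surface $\Sigma$ deformation retracts onto the union of the circles around
$0$ and $o$ and an arc joining them. Since the fibre is connected, the data on
these two circles extend to a section over $\Sigma$. We need its restriction
to the third circle to be homotopic to the derivative of one of the germs
\eqref{eq:germs}.

Evaluate a section over the third circle on the polar frame and
orthonormalise. This gives a path $\gamma:[0,\pi]\to SO(3)$ with
$\gamma(\pi)=S^2\gamma(0)$. If $\tilde\gamma$ is a lift to $SU(2)$, then
$\tilde\gamma(\pi)\tilde\gamma(0)^{-1}$ is one of the two lifts of the
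rotation $S^2$. Since $SU(2)$ is simply connected, this element determines the
homotopy class of the section. For the germs \eqref{eq:germs},
$\gamma(\theta)\gamma(0)^{-1}$ is the rotation about the vertical axis by
$\theta$ and by $-\theta$ respectively. These give the two different lifts.
Hence one of the germs lies in the required class.
\end{proof}

Choose $\epsilon_0>0$ so small that $\Psi_0=Y(\cdot,0)$ and
Lemma~\ref{lem:zones} applies for $|z|\le2\epsilon_0$. Let $\chi$ be a radial
cutoff supported in this disc and equal to $1$ for $|z|\le\epsilon_0$. Let
$\vec H_0$ be the mean curvature vector of $\Psi_0$. The approximate solution is
\[
\Psi=\chi Y+(1-\chi)(\Psi_0+t\vec H_0).
\]
For some $\tau_1>0$, the map $\Psi$ is smooth and equivariant on
$\T\times[-\tau_1,0]$, and it is an immersion except at $(0,0)$. From now on
$g,\nu,A$ and $H=\vec H\cdot\nu$ refer to $\Psi$. The error
\[
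F=H-\Psi_t\cdot\nu
\]
is smooth and admissible. It vanishes for $|z|\le\epsilon_0$, and it vanishes
at $t=0$.

\subsection{Norms, and the equation for the correction}
We work on $\Omega=\T\times[-\tau_0,0)$, where $\tau_0\le\tau_1$. The
\emph{cell} of $q=(z_q,t_q)\in\Omega$ is the part of $\Omega$ given by
\[
z=z_q+\ell(q)\hat z,\qquad t=t_q+\sigma(q)^2\hat t,\qquad
|\hat z|\le\tfrac18,\quad -\tfrac1{64}\le\hat t\le0 .
\]
On a cell, $|z|$ changes by at most $\ell/8$. Each $r_j$ increases backwards
in time, by $O(\sigma^2)=O(\ell)$. Also $\sigma\lesssim\rho^m$. Hence
$\ell,p,\sigma,\rho$ are comparable on the cell to their values at $q$.

In the variables $(\hat z,\hat t)$, the map $\sigma(q)^{-1}\Psi$ has
\emph{bounded geometry}: its induced metric is uniformly equivalent to
$|d\hat z|^2$, and its derivatives of each positive order are uniformly bounded.
For spatial derivatives this is \eqref{eq:size}. Derivatives involving
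$\hat t$ are $O(\sigma)$, because $\Psi$ is smooth up to $t=0$.

Let $|f|_{0,q}$ be the parabolic H\"older norm $C^{1/2,1/4}$ of $f$ on the
cell of $q$, in the variables $(\hat z,\hat t)$. Let $|u|_{2,q}$ be the sum of
these norms for $u$, $\nabla_{\hat z}u$, $\nabla^2_{\hat z}u$ and
$\partial_{\hat t}u$. Fix a non-integer $K>4m^2a_1+1$. Since
$\sigma\ge\ell^m$ and $\ell\gtrsim\rho^{2ma_1}$, we have
\begin{equation}\label{eq:K}
\rho^K\lesssim\rho\,\sigma^2 .
\end{equation}
Let $\cX$ and $\cY$ be the Banach spaces of admissible functions with norms
\begin{equation}\label{eq:norms}
\|u\|_{\cX}=\sup_{q}\rho(q)^{-K}|u|_{2,q},\qquad
\|f\|_{\cY}=\sup_{q}\rho(q)^{-K}\sigma(q)^2|f|_{0,q}.
\end{equation}

We seek $X=\Psi+u\nu$. If $\nu_u$ and $H_u$ are its normal and scalar mean
curvature, then \eqref{eq:mcf} is equivalent to
\[
u_t=\frac{H_u-(\Psi_t+u\nu_t)\cdot\nu_u}{\nu\cdot\nu_u}.
\]
The first variations of $\nu_u$ and $H_u$ at $u=0$ are $-\nabla_gu$ and
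$\Delta_gu+|A|^2u$. So the equation is
\begin{equation}\label{eq:u}
\cL u=F+\cN(u),\qquad \cL=\partial_t-\Delta_g-|A|^2-\Psi_t\cdot\nabla_g ,
\end{equation}
where $\cN$ is a smooth function of $(z,t,u,\nabla u,\nabla^2u)$ which
vanishes to second order in its last three arguments. By equivariance, $\cL$
and $\cN$ preserve admissibility.

\begin{lem}\label{lem:nonlinear}
We have $\|F\|_{\cY}\lesssim\tau_0^{3/4}$. For $u,v$ in a small ball of $\cX$,
whose radius does not depend on $\tau_0$, the map $\Psi+u\nu$ is an immersion and
\[
\|\cN(u)-\cN(v)\|_{\cY}\lesssim(\|u\|_{\cX}+\|v\|_{\cX})\|u-v\|_{\cX}.
\]
\end{lem}

\begin{proof}
On the support of $F$ all weights are comparable to $1$. As $F$ is smooth and
vanishes at $t=0$, the first bound follows. Next rescale a cell by $\sigma(q)$.
This preserves \eqref{eq:mcf} and replaces $u$ and $\cN(u)$ by $u/\sigma$ and
$\sigma\cN(u)$. By \eqref{eq:K}, $u/\sigma$ is small in $|\cdot|_{2,q}$.
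Bounded geometry then shows that the graph is immersed, and that
\[
\sigma^2|\cN(u)-\cN(v)|_{0,q}\lesssim
\sigma^{-1}(|u|_{2,q}+|v|_{2,q})\,|u-v|_{2,q}.
\]
Since $\rho^K\lesssim\sigma$, the second bound follows.
\end{proof}

\section{Bounds for the linearisation around a single bubble}\label{sec:bubble}

In this section $\zeta=e^{x+i\theta}$. We begin with a comparison principle
which expresses the absence of the angular frequencies $0$ and $\pm1$.

\begin{lem}\label{lem:barrier}
Let $J\subset\R$ be an open interval, let $b$ be positive and continuous on
$\R$, and let $s_1\le\infty$. Let $v$ be a bounded admissible solution of
\[
b(x)v_s-v_{xx}-v_{\theta\theta}=\psi\quad\text{on }
J\times(\R/2\pi\Z)\times(-\infty,s_1)
\]
which vanishes continuously at the finite endpoints of $J$. If
$|\psi|\le\kappa_0+\kappa_1\sech x$, then $|v|\le3(\kappa_0+\kappa_1\sech x)$
holds for both the even and the odd part of $v$ under $\theta\mapsto-\theta$.
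\end{lem}

\begin{proof}
Both parts are admissible, and they solve the equation with sources obeying
the same bound. The odd part vanishes at $\theta=0$ and $\theta=\frac\pi2$.
The even part vanishes at $\theta=\pm\frac\pi4$. After a rotation it therefore
suffices to bound a solution $v$ on $|\theta|\le\frac\pi4$ which vanishes on
both sides.

On this interval $\Theta=\cos\frac{3\theta}2$ lies in $[\frac13,1]$. Each of
$\phi=1,\sech x,\cosh x$ satisfies $\phi''\le\phi$, and so
\[
-(\partial_x^2+\partial_\theta^2)(\phi\Theta)\ge\tfrac54\phi\Theta\ge\tfrac13\phi .
\]
Given $\varepsilon>0$, there are arbitrarily large compact intervals
$J'\subset\bar J$ at whose endpoints $|v|\le\varepsilon\Theta\cosh x$. Choose
$0<\eta\le1$ with $\eta b\le1$ on $J'$. Then
\[
\big(3\kappa_0+3\kappa_1\sech x+\varepsilon\cosh x+\varepsilon e^{-\eta s}\big)\Theta
\]
is a supersolution for the sources $\pm\psi$. It dominates $|v|$ on the lateral
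boundary and for all sufficiently negative $s$. Apply the maximum principle
and let $\varepsilon\to0$.
\end{proof}

The linearisation of \eqref{eq:mcf} at the static solution $E_j$ is
\[
\cL_j=\partial_s-\Lambda_j^{-1}\big(\Delta+|\zeta|^{-2}V_j\big).
\]
It acts on $D_j\times\R$, where $D_1=\C$ and $D_j=\C\setminus\{0\}$ for
$j\ge2$. We define cells and local norms there using $\ell_j,\sigma_j$ in
place of $\ell,\sigma$.

\begin{lem}\label{lem:bubble}
For every admissible $h$ with $\sup_q\sigma_j^2|h|_{0,q}<\infty$, the
equation $\cL_jv=h$ has a unique bounded admissible solution on
$D_j\times\R$. It satisfies
\[
\sup_q|v|_{2,q}\lesssim\sup_q\sigma_j^2|h|_{0,q}.
\]
\end{lem}

\begin{proof}
Write $d=d_j$ and $b=|\zeta|^2\Lambda_j\le\sigma_j^2$. In the variables
$(x,\theta)$ the equation is
\begin{equation}\label{eq:cyl}
bv_s-v_{xx}-v_{\theta\theta}-Vv=bh,\qquad V=2d^2\sech^2(dx)\lesssim\sech x .
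\end{equation}

\emph{(1): A bounded, admissible, time independent solution with $h=0$
vanishes.} The angular frequencies are $\pm k$ with $k\in\{2,6,10,\dots\}$.
Each Fourier coefficient is a combination of
\[
e^{kx}\big(k-d\tanh(dx)\big)\quad\text{and}\quad
e^{-kx}\big(k+d\tanh(dx)\big).
\]
As $d$ is odd, $k\ne d$. So the first function grows at $+\infty$ and decays
at $-\infty$, and the second does the opposite. No nonzero combination is
bounded.

\emph{(2): A bounded admissible solution with $h=0$, defined for all
$x,s\in\R$, vanishes.} It suffices to treat the convolution of $v$ with a
test function of $s$. We may thus assume that $v_s$ is also a bounded solution.
Lemma~\ref{lem:barrier}, with sources $Vv$ and $Vv_s$, gives
$|v|+|v_s|\lesssim\sech x$. Interior estimates on cylinders of unit width and
duration $b(x)$ then give
\[
|\nabla_{x,\theta}v|+|\nabla_{x,\theta}v_s|+b|v_s|\lesssim\sech x .
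\]
Hence the energy
$\mathcal E(s)=\iint(|\nabla_{x,\theta}v|^2-Vv^2)\,dx\,d\theta$ is bounded,
and we may integrate by parts to get
\[
\mathcal E'(s)=-2\iint b\,v_s^2\,dx\,d\theta .
\]
In particular $bv_s^2$ is integrable over space and time. Along suitable
sequences $s_k\to\pm\infty$, the translates $v(\cdot,s_k+\cdot)$ therefore
converge locally smoothly to time independent solutions. These vanish by
\emph{(1)}. By dominated convergence and monotonicity,
$\mathcal E(\pm\infty)=0$. So $v_s=0$, and $v=0$ by \emph{(1)}.

\emph{(3): An a priori bound.} Let $J_R=(-R,R)$ if $j\ge2$, and
$J_R=(-\infty,R)$ if $j=1$. We claim that for large $R$, every bounded
admissible solution of \eqref{eq:cyl} on $\{x\in J_R,\ s\in\R\}$ with zero
boundary values satisfies
\begin{equation}\label{eq:apriori}
\sup|v|\le C\sup|bh|,
\end{equation}
with $C$ independent of $R$. If not, there are $R_k\to\infty$ and solutions
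with $\sup|v_k|=1$ and $\sup|bh_k|\to0$. Lemma~\ref{lem:barrier} gives
$|v_k|\le o(1)+C\sech x$. So the points where $|v_k|\ge\frac12$ have bounded
$x$. Translate one of them to $s=0$. By interior estimates, a subsequence
converges locally uniformly to a nonzero bounded solution with $h=0$. This
contradicts \emph{(2)}.

\emph{(4): Existence.} Consider the annulus $e^{-R}<|\zeta|<e^R$, or the disc
$|\zeta|<e^R$ if $j=1$. With Dirichlet conditions, the operator
$\Lambda_j^{-1}(\Delta+|\zeta|^{-2}V_j)$ is self-adjoint on the admissible
functions in $L^2(\Lambda_j)$. It has compact resolvent, and by
\eqref{eq:apriori} it has no kernel. Apply Duhamel's formula from $s=-\infty$
on its negative spectral subspace, and from $s=+\infty$ on its finite
dimensional positive subspace. This gives a solution in $L^\infty_sL^2$, which
is bounded by local estimates. It satisfies \eqref{eq:apriori}. Let
$R\to\infty$ along a subsequence, and apply the Schauder estimate on each cell.
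This gives the solution and the stated bound. Uniqueness follows from
\emph{(2)}.
\end{proof}

\section{Bounds for the linearisation around the branched plane}\label{sec:cone}

The heat operator of the $m$-fold plane is
\[
\cL_{N+1}=\partial_t-|z|^{2-2m}\Delta\quad\text{on }
(\C\setminus\{0\})\times(-\infty,0).
\]
On this domain we define cells using $\ell=|z|$ and $\sigma=|z|^m$. We define
spaces $\cX_*,\cY_*$ of admissible functions by \eqref{eq:norms}, with the same
$\rho$ and $K$.

\begin{lem}\label{lem:cone}
The operator $\cL_{N+1}:\cX_*\to\cY_*$ has a bounded linear right inverse.
\end{lem}

\begin{proof}
Let $\|h\|_{\cY_*}\le1$.

\emph{(1): The forward solution.} Suppose first that $h$ is supported in
$\{\frac12\le\rho\le2\}$. On $\varepsilon<|z|<\varepsilon^{-1}$, let
$v^\varepsilon$ solve $\cL_{N+1}v^\varepsilon=h$ with zero boundary values
and $v^\varepsilon=0$ for $t\le-2^{2m}$. Lemma~\ref{lem:barrier}, with
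$b=|z|^{2m}$, gives $|v^\varepsilon|\lesssim1$. A subsequence converges to a
bounded admissible solution $v$. By the same lemma $v$ is unique, and so it is
linear in $h$.

\emph{(2): The solution $v$ is smooth near $(0,0)$, with uniform bounds.} Put
$\omega=|z|^{2m-2}$, which is a polynomial in $z,\bar z$. In the region
$\{\rho<\frac12,\ |z|\geq\varepsilon\}$, each
$y=\partial_t^kv^\varepsilon$ is smooth, solves $\omega y_t=\Delta y$, and
vanishes on $|z|=\varepsilon$.

Let $\mathcal C'\subset\mathcal C$ be cylinders $\{|z|<r,\ \tau<r^{2m}\}$
with two different radii in $[\frac18,\frac14]$. Let $\eta$ be a product
cutoff between them. Its spatial gradient is supported where
$\omega\gtrsim1$. Testing with $\eta^2y$ and with $\eta^2y_t$ gives
\[
\iint_{\mathcal C'}|\nabla y|^2\lesssim\iint_{\mathcal C}\omega y^2,\qquad
\iint_{\mathcal C'}\omega y_t^2\lesssim\iint_{\mathcal C}|\nabla y|^2 ,
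\]
with constants depending on the radii but not on $\varepsilon$.

Iterate these inequalities and let $\varepsilon\to0$. We find that every
$\partial_t^kv$ is bounded in $L^2_tH^1_z$ on the cylinder of radius
$\frac18$, and hence in $L^\infty_tH^1_z$. A point has zero capacity in the
plane, so the equation $\Delta\partial_t^kv=\omega\,\partial_t^{k+1}v$ holds
across $z=0$. Repeated use of elliptic regularity now bounds all derivatives
of $v$ near $z=0$, up to $t=0$.

\emph{(3): Removal of the Taylor polynomial.} Give $z,\bar z$ degree $1$ and
give $t$ degree $2m$. Let $T$ be the sum of the terms of degree less than $K$
in the Taylor series of $v$ at $(0,0)$. The operator $\omega\partial_t-\Delta$
lowers degrees by exactly two. Hence each homogeneous part of $T$ solves the
homogeneous equation. Also $T$ is admissible and linear in $h$, and its
coefficients are bounded. Thus $u=v-T$ solves $\cL_{N+1}u=h$, and
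\[
|u|\lesssim\min\big(\rho^{\lceil K\rceil},\rho^{\lfloor K\rfloor}\big).
\]

\emph{(4): Summation.} For general $h$, take a dyadic partition of unity in
$\rho$ and write $h=\sum_{k\in\Z}h_k$, with $h_k$ supported in
$\{2^{k-1}\le\rho\le2^{k+1}\}$ and $\|h_k\|_{\cY_*}\lesssim1$. The scaling
$(z,t)\mapsto(2^kz,2^{2mk}t)$ and step \emph{(3)} give solutions $u_k$ with
\[
|u_k|\lesssim2^{kK}\min\big((2^{-k}\rho)^{\lceil K\rceil},
(2^{-k}\rho)^{\lfloor K\rfloor}\big).
\]
Since $K$ is not an integer, $u=\sum u_k$ converges locally uniformly and
$|u|\lesssim\rho^K$. The Schauder estimate on cells gives
$\|u\|_{\cX_*}\lesssim1$.
\end{proof}

\section{Inversion of the linearisation around the whole tower}\label{sec:inverse}

\begin{prop}\label{prop:inverse}
For small $\tau_0$, the operator $\cL:\cX\to\cY$ has a linear right inverse
$\mathcal R$ whose norm is bounded independently of $\tau_0$.
\end{prop}

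\begin{proof}
We shall fix a small $\delta>0$ with $\delta^{0.2}<\epsilon_0$, and then take
$\tau_0\le\delta^3$ small.

\emph{(1): The cutoffs.} Let $\vartheta$ be smooth and nondecreasing, equal to
$0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $k\in\{3,5,7\}$ put
$\eta_{0,k}=0$, $\eta_{N+2,k}=1$, and
\[
\eta_{j,k}=\vartheta\Big(\frac{10\log(|z|/r_{j+1})}{\log\tau}-k\Big)
\quad(1\le j\le N),\qquad
\eta_{N+1,k}=\vartheta\Big(\frac{10\log|z|}{\log\delta}-k\Big).
\]
For $j\le N$, the function $\eta_{j,k}$ falls from $1$ to $0$ as $|z|$ grows
from $r_{j+1}\tau^{(k+1)/10}$ to $r_{j+1}\tau^{k/10}$. Define
\[
\chi_j=\eta_{j,5}-\eta_{j-1,5},\qquad
\tilde\chi_j=\eta_{j,3}-\eta_{j-1,7},\qquad 1\le j\le N+2 .
\]
Then $\sum_j\chi_j=1$ and $\tilde\chi_j\chi_j=\chi_j$. For $j\le N+1$, every
cell meeting $\supp\tilde\chi_j$ lies in $Z_j\cap\{|z|\le\delta^{0.2}\}$.
There $\Psi=Y$ and $\Delta_g=\Lambda^{-1}\Delta$. The function
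$\tilde\chi_{N+2}$ is supported in $\{|z|\ge\delta^{0.8}\}$.

In the variables of a cell, all derivatives of these cutoffs of a fixed
positive order are $O(|\log\delta|^{-1})$. For time derivatives this uses the
bound $\sigma^2\lesssim\tau$, which holds wherever the cutoffs depend on $t$.
Consequently, on each cell,
\begin{equation}\label{eq:comm}
\sigma^2\big|[\cL,\tilde\chi_j]u\big|_{0,q}\lesssim|\log\delta|^{-1}|u|_{2,q}.
\end{equation}
Given $f\in\cY$, we now construct functions $u_j$, linear in $f$, for which
$\cL(\tilde\chi_ju_j)$ is close to $\chi_jf$.

\emph{(2): The bubbles, $1\le j\le N$.} Set
\[
\beta=\frac K{2m},\qquad \zeta=\frac z{r_j(t)},\qquad
s=\int_{-\tau_0}^t\frac{dt'}{\lambda_j(t')^2}\in[0,\infty).
\]
Regard $h=\lambda_j^2\tau^{-\beta}\chi_jf$ as a function of $(\zeta,s)$.
Extend it by zero to all $\zeta\in D_j$, and by its value at $s=0$ to $s<0$.

By \eqref{eq:zonej}, the quantities $\tau,r_j,\lambda_j$ vary by a factor
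$1+O(\tau^{0.2})$ on a cell meeting $\supp\tilde\chi_j$. Thus the change of
variables takes such cells to sets comparable to the cells of
Section~\ref{sec:bubble}, with equivalent local norms. Moreover
$\rho^K\sim\tau^\beta$ and $\sigma\sim\lambda_j\sigma_j$ there. Hence
$\sup_q\sigma_j^2|h|_{0,q}\lesssim\|f\|_{\cY}$.

Let $v$ be the solution given by Lemma~\ref{lem:bubble}, and put
$u_j=\tau^\beta v$. On the cells in question,
$|u_j|_{2,q}\lesssim\rho^K\|f\|_{\cY}$. Since $\partial_t\zeta=a_j\zeta/\tau$,
direct calculation gives
\begin{align*}
\cL u_j-\chi_jf={}&\frac1\tau\big(a_j\,z\cdot\nabla-\beta\big)u_j
-\Psi_t\cdot\nabla_gu_j\\
&+\Big(\frac{r_j^2}{\lambda_j^2\Lambda_j}-\frac1\Lambda\Big)\Delta u_j
+\Big(\frac{r_j^2V_j}{\lambda_j^2\Lambda_j|z|^2}-|A|^2\Big)u_j ,
\end{align*}
where $z\cdot\nabla$ is the radial dilation field.

Multiply by $\sigma^2$ and pass to the variables of the cell. The coefficients
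in the first line are $O(\sigma^2/\tau+\sigma)$. Those in the second line are
$O(\tau^{0.1})$, by \eqref{eq:zonej}. All of them have bounded first
derivatives, so by interpolation their H\"older norms are $O(\tau^{0.05})$.
Together with \eqref{eq:comm} this yields
\begin{equation}\label{eq:patch}
\|\tilde\chi_ju_j\|_{\cX}\lesssim\|f\|_{\cY},\qquad
\|\cL(\tilde\chi_ju_j)-\chi_jf\|_{\cY}\lesssim|\log\delta|^{-1}\|f\|_{\cY}.
\end{equation}

\emph{(3): The branched plane.} Extend $\chi_{N+1}f$ by zero to
$\C\setminus\{0\}$, and by its value at $t=-\tau_0$ to earlier times. Since
$\rho$ increases backwards in time, the extension has $\cY_*$-norm
$O(\|f\|_{\cY})$. Let $u_{N+1}$ be the solution given by Lemma~\ref{lem:cone}.

On cells meeting $\supp\tilde\chi_{N+1}$, the rescaled coefficients of
$\sigma^2(\cL-\cL_{N+1})$ are $O(\delta^{0.2})$, by \eqref{eq:zonecone}. By
interpolation their H\"older norms are $O(\delta^{0.1})$. With \eqref{eq:comm}
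we obtain \eqref{eq:patch} for $j=N+1$ as well.

\emph{(4): The exterior.} Interpolate between $\cL$ and $\partial_t-\Delta$
with a radial cutoff, so as to obtain a smooth uniformly parabolic operator on
$\T\times[-\tau_1,0]$ which equals $\cL$ for $|z|\ge\delta$. Let $u_{N+2}$ be
the solution for this operator with source $\chi_{N+2}f$ and zero data at
$t=-\tau_0$. It is admissible, and by the Schauder estimate its unweighted
$C^{5/2,5/4}$ norm is at most $C_\delta\|f\|_{\cY}$.

The only error is $[\cL,\tilde\chi_{N+2}]u_{N+2}$, which involves just
$u_{N+2}$ and $\nabla u_{N+2}$. Since the initial data vanish, interpolation
bounds their $C^{1/2,1/4}$ norms by $C_\delta\tau_0^{1/4}\|f\|_{\cY}$. For
$|z|\ge\delta$ all weights are comparable to $1$, with constants depending on
$\delta$.

\emph{(5): Conclusion.} The operator
$\mathcal Gf=\sum_{j=1}^{N+2}\tilde\chi_ju_j$ satisfies
\[
\|\mathcal G\|_{\cY\to\cX}\le C_\delta,\qquad
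\|\cL\mathcal G-I\|_{\cY\to\cY}\le C|\log\delta|^{-1}+C_\delta\tau_0^{1/4}.
\]
Choose $\delta$, and then $\tau_0$, so that the last expression is at most
$\frac12$. Then $\mathcal R=\mathcal G(\cL\mathcal G)^{-1}$ is the required
right inverse.
\end{proof}

\section{The exact solution and its asymptotics}\label{sec:exact}

\begin{prop}\label{prop:exact}
For small $\tau_0$, equation \eqref{eq:u} has a solution with
$\|u\|_{\cX}\lesssim\tau_0^{3/4}$. The map $X=\Psi+u\nu$ is a smooth family of
immersions solving \eqref{eq:mcf} on $\T\times(-\tau_0,0)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:nonlinear} and Proposition~\ref{prop:inverse}, the map
$u\mapsto\mathcal R(F+\cN(u))$ is a contraction of a ball of radius
$C\tau_0^{3/4}$ in $\cX$. Its fixed point solves \eqref{eq:u}, and the
corresponding graph is immersed. The equation is quasilinear and parabolic
with smooth coefficients, so $u$ is smooth for $t>-\tau_0$ by the Schauder
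estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:K}, $|u/\sigma(q)|_{2,q}\lesssim\rho\sigma$ on every cell.
Bounded geometry gives
\begin{equation}\label{eq:compare}
\begin{gathered}
|\nabla^k(X-\Psi)|\lesssim\rho\,\sigma^2\ell^{-k}\quad(k=0,1,2),\qquad
d\mu_X=\big(1+O(\rho\sigma)\big)d\mu_\Psi,\\
\big||A_X|-|A_\Psi|\big|+|H_X-H_\Psi|\lesssim\rho .
\end{gathered}
\end{equation}

\emph{Proof of (i).} Divide $P(r_j\zeta,t)$ and $Q(r_j\zeta,t)$ by
$(\lambda_j/r_j)^{1/2}$. By \eqref{eq:balance}, the coefficients of
$\zeta^{e_{j-1}}$ and $\zeta^{e_j}$ become $1$, and all others tend to zero.
Hence $\lambda_j^{-1}M(r_j\zeta,t)\to E_j$ locally smoothly on $\C$. By
\eqref{eq:factor}, the same is true of $Y$, which equals $\Psi$ near $0$.
For $\zeta$ in a bounded set we have $\ell\lesssim r_j$ and
$r_jp^2\lesssim\lambda_j$. So for $k\le2$,
\[
\lambda_j^{-1}r_j^k\,|\nabla^k(X-\Psi)|
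\lesssim\lambda_j^{-1}r_j^k\ell^{2-k}p^4\lesssim\lambda_j\longrightarrow0 .
\]

\emph{Proof of (ii).} Away from $z=0$, the function $u$ is bounded in
$C^{5/2,5/4}$ up to $t=0$. By the Schauder estimates it extends smoothly to
that time, and the limit $X(\cdot,0)$ is immersed by \eqref{eq:compare} and
the smallness of $u$. The bound $|u|\lesssim\rho^K$ gives uniform convergence
on $\T$. Together with \eqref{eq:factor}, it also gives
\[
X(z,0)=M(z,0)+O(|z|^{m+1}),\qquad \nabla X(z,0)=\nabla M(z,0)+O(|z|^m).
\]
As $M(\cdot,0)$ is the standard $m$-fold branched cover of the horizontal
plane, this proves (ii).

\emph{Proof of (iii).} By \eqref{eq:PQ}, $P$ and $Q$ have no common zero for
$t<0$. So $Q/P$ has degree $e_N$, and \eqref{eq:weiermetric} gives
$\int_\C|\nabla\nu_M|^2=8\pi e_N$. The polynomial $PQ'-QP'$ has degree at most
$2e_N-2$ and coefficients $O(\tau)$. For fixed $r>0$, therefore,
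$|\nabla\nu_M|^2\lesssim_r\tau^2|z|^{-4}$ on $|z|\ge r$, and
\[
\int_{|z|<r}|\nabla\nu_M|^2\longrightarrow8\pi e_N .
\]
The last bound in \eqref{eq:size}, together with \eqref{eq:compare}, now
yields for small $r$
\[
\limsup_{t\to0}\Big|\int_{|z|<r}|A_X|^2d\mu_t-8\pi e_N\Big|\lesssim r .
\]
Combined with the smooth convergence away from $0$, this is (iii).

\emph{Proof of (iv).} Bounded geometry and \eqref{eq:compare} give
$|A_X|\lesssim\sigma^{-1}$, and $\sigma\ge r_1c_0^2=\lambda_1$. The matching
lower bound follows from (i) with $j=1$. For $|z|\le\epsilon_0$ we have
$H_\Psi=Y_t\cdot\nu$, which is bounded because $Y$ is analytic at $(0,0)$.
Elsewhere $\Psi$ is a smooth immersion up to $t=0$. So $H_\Psi$ is bounded,
and by \eqref{eq:compare} so is $H_X$.
\end{proof}

\end{document}
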